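\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\sE}{\mathsf E}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1.} }
\newcommand{\qed}{\hfill\rule{.2cm}{.2cm}\par\medskip}

\begin{document}

\title{A dynamical transition for polymers\\ inside the weak disorder phase}
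\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Langevin dynamics of a directed polymer with Gaussian steps in a bounded random potential on $\R^d$, $d\ge15$. Let $p^*$ be the critical integrability exponent of the normalized partition function, and $D_n$ the effective diffusion constant of a chain of $n$ monomers. We prove that $D_n$ is of order $1/n$, as without disorder, if $p^*>3/2$, and that it is smaller by a power of $n$ if $p^*<3/2$. The mobility of the polymer therefore vanishes strictly beyond the $L^2$ region and strictly before the end of weak disorder.
\\[.3cm]\textbf{Keywords:} Directed polymers, weak disorder, Langevin dynamics, mobility, traps, Hardy inequality.
\\[.3cm]\textbf{AMS subject classifications:} Primary 60K37. Secondary 60G42, 82C44, 82D60.
\end{abstract}

\section{Polymer dynamics and the main theorem}

\subsection{Motivation}

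In dimension $d\ge3$ and at high temperature, the normalized partition function $W_n$ of a directed polymer is a uniformly integrable martingale \cite{IS,Bol}. This property defines weak disorder, a regime in which the path is diffusive \cite{CY}. Comets and Liu \cite{CL} showed that, for small inverse temperature $\beta$, the martingale approaches its limit at rate $n^{-(d-2)/4}$ with a Gaussian error. Gaussian fluctuations were later established in the whole $L^2$ region \cite{CN,LZ}.

The rest of the phase is organized by the exponent $p^*$ below which $W_n$ is bounded in $L^p$. On the lattice, $p^*$ is the tail exponent of the limit, and it determines the rate of convergence of spatial averages \cite{Junk,JL2}. Junk and Lacoin \cite{JL1} proved that weak disorder ends when $p^*=1+2/d$. Thus two values of $p^*$ are known to be special: at $2$ the size of the corrections changes, and at $1+2/d$ the polymer localizes. In between, the disorder is invisible to leading order in equilibrium.

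Physically, weak disorder is the phase where an elastic line is freed from the impurities by thermal motion, and the line is expected to relax diffusively there (see e.g.\ \cite{NP}). This is a statement about dynamics, and it is natural to ask where it holds. Does the disorder merely change the friction of the line by a finite factor, all the way to the localization transition?

We answer this question in high dimension. The answer is no, and the change occurs at a third value, $p^*=3/2$. The heuristic reason is as follows. A region which multiplies the weight of the path by $v$ has probability about $v^{-p^*}$, so a fraction $v^{1-p^*}$ of the monomers sit in such a trap. A trap holds its monomer for a time $v$, and during that time it immobilizes $\sqrt v$ neighbouring monomers. The friction should then be finite exactly when $\sum_v v^{1-p^*}\sqrt v$ converges along dyadic $v$.

The closest works on such dynamics that we know of are in the physics literature. Kinzelbach and Horner \cite{KH} and Cugliandolo, Kurchan and Le Doussal \cite{CKL} describe a breaking of ergodicity for elastic manifolds in the mean-field limit $d=\infty$. Our transition takes place in finite dimension, and its mechanism is nearer to Bouchaud's trap model \cite{Bou}. To our knowledge, neither the threshold $3/2$ nor the slow regime inside weak disorder has been identified before.

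\subsection{Notations}

$\bullet$ {\it The walk:} under $P$, $(S_t)_{t\in\Z}$ is a two-sided walk on $\R^d$ with standard Gaussian steps and $S_0=0$. We write $g_t$ for the density of $S_t$ and $P[\cdot]$ for the expectation.

\noindent$\bullet$ {\it The environment:} $\omega=(\Pi_t)_{t\in\Z}$ is a sequence of independent unit Poisson processes on $\R^d$, with law $\PP$ and expectation $\E$. The potential $\eta(t,x)$ is a fixed measurable function of $(\Pi_t-x)\cap B(0,1)$. We assume that $\eta$ and its first two derivatives in $x$ are bounded by a constant. For $\beta\ge0$ put
\[
\zeta(t,x)=e^{\beta\eta(t,x)}/\E\,e^{\beta\eta(0,0)} .
\]
Translating each $\Pi_t$ by its own deterministic vector preserves $\PP$. We call this {\it shear invariance}.

\noindent$\bullet$ {\it The partition function} and its exponent are
\[
W_n=P\Big[\prod_{t=0}^{n-1}\zeta(t,S_t)\Big],\qquad
p^*=p^*(\beta)=\sup\Big\{p\ge1:\ \sup_n\E W_n^p<\infty\Big\}.
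\]
In particular, $p^*>1$ implies weak disorder. Let $Q_n$ be the probability measure with density $\prod_{t=0}^{n-1}\zeta(t,S_t)$ with respect to $P\otimes\PP$. Under $Q_n$ the path has law $P$. Given the path, the $\Pi_t$ are independent, and $\Pi_t$ is modified only inside $B(S_t,1)$.

\noindent$\bullet$ {\it The dynamics:} in a fixed environment, a chain $(S_0,\dots,S_{n-1})$ with free ends evolves in the time $\tau$ by
\[
dS_t=-\partial_t\mathcal H\,d\tau+\sqrt2\,dB_t(\tau),\qquad
\mathcal H=\frac12\sum_{t=1}^{n-1}|S_t-S_{t-1}|^2-\beta\sum_{t=0}^{n-1}\eta(t,S_t).
\]
Here $\partial_t$ is the gradient in $S_t$, and the $B_t$ are independent Brownian motions.

Fix a unit vector $\ba$. A function of $(S,\omega)$ is {\it invariant} if it is unchanged when $S$ and $\omega$ are translated by the same vector. Its $P\otimes\PP$-expectation does not depend on which point of the walk is pinned at the origin. Define
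\begin{equation}\label{Dn}
D_n=\inf_f\cE_n(f),\qquad \cE_n(f)=Q_n\Big[\sum_{t=0}^{n-1}|\partial_tf|^2\Big].
\end{equation}
The infimum is over $f(S_0,\dots,S_{n-1},\omega)$, locally Lipschitz in $S$, such that $f-\ba\cdot S_0$ is invariant and square integrable.

The chain and the environment, seen from $S_0$, form a reversible process with stationary law $Q_n$. By the classical theory \cite{KV,DFGW}, the centre of mass in the direction $\ba$ rescales to a Brownian motion with variance $2D_n\tau$. Only the definition \eqref{Dn} is used below. For $\beta=0$ one has the Rouse law $D_n=1/n$.

Convex combinations of test functions on two disjoint subchains give $D_{n+m}\le\theta^2D_n+(1-\theta)^2D_m$ for $\theta\in[0,1]$. So $1/D_n$ is superadditive, and
\begin{equation}\label{super}
\mu(\beta):=\lim_n nD_n=\inf_n nD_n\in[0,1],\qquad n'D_{n'}\le 2nD_n\quad(n'\ge n).
\end{equation}
We call $\mu$ the {\it mobility}. Constants $c,C$ may depend on $d$, $\eta$, $\beta$ and fixed exponents. Other dependences are shown by subscripts. We write $\br t=1+|t|$.

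\subsection{The threshold $3/2$}

\begin{theorem}\label{main}
Let $d\ge15$ and $\beta\ge0$.
\begin{itemize}
\item[(a)] If $p^*(\beta)>3/2$, then $\mu(\beta)>0$, so that $\mu(\beta)/n\le D_n\le1/n$ for all $n$.
\item[(b)] If $p^*(\beta)<3/2$, then $\mu(\beta)=0$. More precisely, $D_n\le Cn^{-1-c}$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
Let $d\ge15$, and assume that $\max_{|x|\le1}\eta(0,x)<\operatorname{ess\,sup}\eta(0,0)$ a.s. Then each of the following holds on a non-empty open set of values of $\beta$:
\begin{itemize}
\item[(i)] $(W_n)$ is unbounded in $L^2$, and the mobility is positive;
\item[(ii)] $(W_n)$ is bounded in $L^p$ for some $p>1+6/d$, and the mobility is zero.
\end{itemize}
\end{corollary}

An example is obtained by mollifying $x\mapsto1-\exp(-\#(\Pi_t\cap B(x,1/2)))$ with a smooth probability density supported in $B(0,1/2)$.

No smallness of $\beta$ is assumed in Theorem \ref{main}. Part (b) requires one good test function. Part (a) is the main difficulty, since every test function must be bounded below, uniformly in $n$, while a long chain meets arbitrarily deep traps and clusters of traps. We compare the polymer with a chain whose traps are attached to the monomers instead of the medium. The errors in this comparison are functions on a second copy of the same model, and a Hardy inequality allows us to sum the resulting hierarchy.

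\begin{remark}
{\rm We do not treat the case $p^*=3/2$. The condition $d\ge15$ comes from the method: we expect the same picture for $d\ge5$, that is, when $1+2/d<3/2$. Gaussian steps are used for shear invariance and for explicit Gaussian computations, so the lattice model is not covered.}
\end{remark}

\noindent{\bf Organization of the paper:} Section \ref{s2} collects the equilibrium estimates and deduces Corollary \ref{cor} from Theorem \ref{main}. Section \ref{s3} proves the theorem, using three lemmas which are established in Section \ref{s4}.

\section{The moment structure}\label{s2}

The results of this section are continuous-space counterparts of lattice results of Junk and Lacoin \cite{JunkLLT,JL2,JL3}. We prove them because the lattice statements do not apply to our model. The two-sided expansion below is in the spirit of the fractional moment criterion of \cite{DGLT}.

For $p\in(1,2]$ put $\gamma=d(p-1)/2$ and
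\[
Y_n(y)=P\Big[\prod_{t=1}^{n-1}\zeta(t,S_t)\,\Big|\,S_n=y\Big],\qquad Z_n=g_nY_n,\qquad \kappa_n(p)=\int\E Z_n(y)^p\,dy,
\]
with $\kappa_0=1$. By shear invariance the law of $Y_n(y)$ does not depend on $y$. Young's inequality for the last step of the walk, and Jensen's inequality, give
\begin{equation}\label{basic}
\kappa_n=c_p\,n^{-\gamma}\,\E Y_n^p,\qquad \kappa_n\le C\,\E W_n^p,\qquad \E W_n^p\le C\,\E Y_n^p .
\end{equation}

\subsection{A dichotomy for the moments}

\begin{proposition}\label{dich}
(i) If $p\in(1,2]$ and $\kappa_n(p)$ is unbounded at $\beta_0$, then for $\beta$ near $\beta_0$ we have $\E W_n^p\ge e^{cn}$ for large $n$.

(ii) If $1+6/d<p<\tilde p\le2$ and $\kappa_n(\tilde p)$ is bounded at $\beta_0$, then for $\beta$ near $\beta_0$ we have $\sup_n\E Y_n^p<\infty$.
\end{proposition}

We need two lemmas, proved at the end of the section. Write $\zeta_t=\zeta(t,S_t)$, $L_0=L_0'=1$, and
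\[
L_i=\zeta_1\cdots\zeta_{i-1}(\zeta_i-1),\qquad L_j'=(\zeta_{n-j}-1)\zeta_{n-j+1}\cdots\zeta_{n-1}.
\]
Let $T_{ij}(y)=g_n(y)P[L_iL'_j\,|\,S_n=y]$. For $l+r<n$, the sum $Z_n^{l,r}=\sum_{i\le l,\,j\le r}T_{ij}$ is the function $Z_n$ with the weights at times $l<t<n-r$ erased.

\begin{lemma}[Two-sided expansion]\label{two}
For $l+r<n$ and $I\subset\{0,\dots,l\}\times\{0,\dots,r\}$,
\[
\int\E\Big|\sum_{(i,j)\in I}T_{ij}(y)\Big|^pdy\le C\sum_{(i,j)\in I}\kappa_i\kappa_j(n-i-j)^{-\gamma},
\]
with $C$ locally bounded in $\beta$.
\end{lemma}

For $M\ge1$, let $X(x,y)$ be the expectation of $\prod_{t=0}^{M-1}\zeta(t,S_t)$ under the bridge from $(0,\sqrt M x)$ to $(M,\sqrt M y)$. Its law does not depend on $(x,y)$.

\begin{lemma}[Block weights]\label{block}
Assume that $\sup_n\E Y_n^p<\infty$ for some $p\in(1+6/d,2]$.

(a) $\sup_M\E X^{-r}<\infty$ for every $r>0$.

(b) Let $\chi$ be bounded and Lipschitz, and $y\ne y'$. As $M\to\infty$, $\E[\chi(X(0,y))\chi(X(0,y'))]$ has a limit which does not depend on $(y,y')$. The same holds for $\E[\chi(X(y,0))\chi(X(y',0))]$.
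\end{lemma}

\pf{Proof of Proposition \ref{dich}}
(i) We have $g_2(x+h)\ge cg_1(x)$ for $|h|\le\sqrt d$, and $\zeta$ is bounded above and below. Hence $Z_{n+1}(y)\ge cZ_n(y')$ whenever $y,y'$ lie in the same unit cube, and likewise at the starting point. Decompose $Z_{n+m+2}$ according to the unit cube containing $S_{n+1}$. Using $(\sum a_i)^p\ge\sum a_i^p$ and independence, we get
\[
\kappa_{n+m+2}\ge c_0\kappa_n\kappa_m,
\]
with $c_0>0$ locally uniform in $\beta$. If $c_0\kappa_{n_0}>1$, which is an open condition in $\beta$, then $\kappa_n$ grows exponentially along an arithmetic progression. The claim follows from \eqref{basic}, since $\E W_n^p$ is non-decreasing.

(ii) Here $\gamma>3$. Since $\kappa_n(p)=Q_n[Z_n(S_n)^{p-1}]$, the sequence $\kappa_n=\kappa_n(p)$ is bounded at $\beta_0$. We first show that it tends to $0$.

Take $k=\lfloor(n-1)/m\rfloor$ disjoint intervals $I_1,\dots,I_k$ of $m$ times in $[1,n-1]$, and let $V_i=\prod_{t\in I_i}\zeta_t^{-1}$. Under $Q_n$ these variables are i.i.d., bounded by $e^{Cm}$, with mean one. Under $V_i\,dQ_n$ the environment in $I_i=(l,n-r)$ has its original law. Jensen's inequality for this environment and Lemma \ref{two} give
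\[
Q_n[V_iZ_n(S_n)^{p-1}]\le\int\E Z_n^{l,r}(y)^p\,dy\le Cm^{2-\gamma}.
\]
The average of the $V_i$ tends to $1$ in every $L^u$, $u<\infty$, and $Z_n(S_n)^{p-1}$ is bounded in $L^{(\tilde p-1)/(p-1)}(Q_n)$. So $\limsup_n\kappa_n\le Cm^{2-\gamma}$ for every $m$, and $\kappa_n\to0$.

Next apply Lemma \ref{two} with $l+r=n-1$ and $l,r\le n/2$. Separating the pairs with $i,j\ge n/4$, we obtain
\begin{equation}\label{rec}
\kappa_n\le Cn^{-\gamma}\Big(\sum_{i\le n/2}\kappa_i\Big)^2+C\max_{n/4\le i\le n/2}\kappa_i^2 .
\end{equation}
Put $\bar\kappa(n)=\sup_{i\ge n}\kappa_i$. For large $n$, the last term is at most $\frac12 4^{-\gamma}\bar\kappa(n/4)$, and the first is $O(n^{2-\gamma})$. By iteration $\bar\kappa(n)=O(n^{2-\gamma})$, so $\Sigma=\sum_i\kappa_i$ is finite. The first term is then $O(n^{-\gamma})$, and a second iteration gives $\kappa_n\le A_0n^{-\gamma}$.

Finally, let $A=\max(2A_0,2C(\Sigma+2)^2)$, with $C$ from \eqref{rec}, and let $n_0$ be large. For $\beta$ near $\beta_0$, continuity gives $\kappa_i\le Ai^{-\gamma}$ for $1\le i\le n_0$, and $\sum_{i\le n_0}\kappa_i\le\Sigma+1$. If $n>n_0$ and $\kappa_i\le Ai^{-\gamma}$ for $1\le i<n$, then $\sum_{i<n}\kappa_i\le\Sigma+2$. Thus \eqref{rec} yields
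\[
\kappa_n\le\tfrac12An^{-\gamma}+CA^2(n/4)^{-2\gamma}\le An^{-\gamma}.
\]
We conclude by induction and \eqref{basic}.\qed

Combining the proposition with \eqref{basic}, we have for $\beta$ near $\beta_0$:
\begin{align}
1+6/d<p<p^*(\beta_0)\wedge2\quad&\Longrightarrow\quad\sup_n\E Y_n^p<\infty,\label{below}\\
(1+6/d)\vee p^*(\beta_0)<p\le2\quad&\Longrightarrow\quad\E W_n^p\ge e^{cn}\ \text{ for large }n.\label{above}
\end{align}

\pf{Proof of Corollary \ref{cor}}
By \eqref{below} and \eqref{above}, the function $\hat p=(1+6/d)\vee(p^*\wedge2)$ is continuous, and $\hat p(0)=2$. Let $\Xi=\int_{[0,1]^d}\zeta(0,x)dx$. It has mean one and, by the assumption, tends to $0$ a.s.\ as $\beta\to\infty$. So $\E\Xi^p\to\infty$ for $p>1$. Restricting the path to the unit cube gives $\E W_n^p\ge(c\,\E\Xi^p)^{n-1}$, with $c$ independent of $\beta$. Hence $\hat p=1+6/d<3/2$ for large $\beta$. The sets $\{3/2<\hat p<2\}$ and $\{1+6/d<\hat p<3/2\}$ are therefore open and non-empty, and Theorem \ref{main} applies.\qed

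\subsection{Proofs of Lemmas \ref{two} and \ref{block}}

\pf{Proof of Lemma \ref{two}}
We use the inequality $\E|\sum_iN_i|^p\le2\sum_i\E|N_i|^p$ for martingale differences \cite{vBE}. Given the environment at times $\ge n-r$, the sums $\sum_{j:(i,j)\in I}T_{ij}$, $i\ge1$, are martingale differences. Split the $i$-th one according to the unit cube containing $S_i$, and colour the cubes by their coordinates modulo $4$. Given the other times, the terms of one colour are independent and centred, so the inequality applies again. Then do the same in $j$, with time reversed. Jensen's inequality on each cube bounds the contribution of $i,j\ge1$ by
\[
C\iiint\E Z_i(x)^p\;g_{n-i-j}(x'-x)^p\;\E Z_j(y-x')^p\,dx\,dx'\,dy=C'\kappa_i\kappa_j(n-i-j)^{-\gamma}.
\]
The terms with $i=0$ or $j=0$ are treated in the same way, with one step omitted.\qed

\pf{Proof of Lemma \ref{block}}
(a) We follow the concentration argument used for polymers in \cite{CH}. Let $Y=Y_M(0)$, and let $P^\omega$ be the corresponding polymer measure. The restrictions of the $\Pi_t$ to the unit cubes $K$ are independent coordinates. Let $\alpha_{t,K}=P^\omega(\mathrm{dist}(S_t,K)\le1)$. Decomposing at time $t$ and using Jensen's inequality,
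\[
\E\sum_{t,K}(Y\alpha_{t,K})^p\le C\sum_{0<t<M}\Big(\frac{t(M-t)}M\Big)^{-\gamma}\E Y_t^p\,\E Y_{M-t}^p\le C.
\]
Also $\PP(Y\ge1/2)\ge c$, because $\E Y=1$ and $\E Y^p\le C$. So the event $\mathcal G=\{Y\ge1/2,\ \|\alpha\|_2\le C\}$ has probability at least $c/2$, for a suitable $C$. By Jensen's inequality,
\[
\log Y(\omega')\ge\log Y(\omega)-C\sum_{t,K}\alpha_{t,K}(\omega)\one\{\omega\ne\omega'\text{ on }(t,K)\}.
\]
For $u\ge2$, every point of $\mathcal G$ is thus at convex distance at least $cu$ from $\{Y\le e^{-u}\}$. Talagrand's inequality \cite[Theorem 4.1.1]{Tal} states that $\PP(\mathcal B)\PP(\mathcal G)\le e^{-h^2/4}$ if all points of $\mathcal G$ are at convex distance at least $h$ from $\mathcal B$. Hence $\PP(Y\le e^{-u})\le Ce^{-cu^2}$, uniformly in $M$. (To have finitely many coordinates, first restrict the bridge to a large ball and then pass to the limit.)

(b) Let $X^{[m]}$ be $X$ with the weights at times $m<t<M-m$ erased. Use Lemma \ref{two} with $l,r\le M/2$, $l+r=M-1$ and $I=\{i\vee j>m\}$. Since $\kappa_i\le Ci^{-\gamma}$, shear invariance gives
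\[
\E|X-X^{[m]}|^p\le Cm^{1-\gamma}+CM^{-\gamma}.
\]
It therefore suffices to prove the claim for $X^{[m]}$ with $m$ fixed. The first and last $m$ steps of the bridge converge in total variation to independent Gaussian steps. So $X^{[m]}(0,y)$ is, up to an error tending to $0$ uniformly in $\omega$, the product of $W_{m+1}$ and an independent backward partition function of $m$ steps started from $(M,\sqrt My)$. The backward factors at $y$ and $y'$ are asymptotically independent, because their starting points drift apart. The limit law of the pair does not depend on $(y,y')$. The other case is symmetric.\qed

\section{Proof of the main theorem}\label{s3}

\subsection{Traps, and proof of part (b)}

By \eqref{above} there is $p<3/2$ with $\E W_m^p\ge e^{cm}$ for large $m$. This is all that we use here.

Let $\widehat W(t,y)$ be the partition function of length $m$ started from $(t,y)$, restricted to paths staying within distance $m^2$ of $y$. Write $\widehat W=\widehat W(0,0)$. For large $m$,
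\[
0\le W_m-\widehat W\le e^{Cm-cm^3}\le1,\qquad \widehat W\le e^{Cm},\qquad|\nabla_y\log\widehat W(t,y)|\le Cm.
\]
Choose $v\in2^{\Z}$ maximizing $v^p\PP(\widehat W\ge v)$, and put $\varpi=\PP(\widehat W\ge v)$. The maximum is at least $e^{cm}$, since only $O(m)$ dyadic levels matter. Thus
\[
e^{cm}\le v\le e^{Cm},\qquad v^{-p}\le\varpi\le v^{-1},\qquad\PP(\widehat W\ge v/2)\le2^p\varpi .
\]
Let $n=m\lceil m^2/(v\varpi)\rceil\le e^{Cm}$. Let $\psi$ be a $1$-Lipschitz radial function, equal to $1$ on $B(0,3m^2)$ and to $0$ outside $B(0,3m^2+1)$. Define a measure which records the traps near the chain, and a test function which follows their barycentre:
\[
\mathfrak m(dy)=m^{d+1}\sum_{t\in m\Z\cap[0,n)}\psi(S_t-y)\one\{\widehat W(t,y)\ge v/2\}\,dy,
\]
\[
N=\mathfrak m(\R^d),\qquad f=\ba\cdot S_0+\frac{\int\ba\cdot(y-S_0)\,\mathfrak m(dy)}{N\vee1}.
\]

Under $Q_n$, the $n/m$ events $\{\widehat W(t,S_t)\ge v\}$ are independent, with probability $\E[W_m;\widehat W\ge v]\ge v\varpi$. If one of them occurs, then $\widehat W(t,\cdot)\ge v/2$ on a ball of radius $c/m$, so $N\ge1$. Hence $Q_n(N<1)\le e^{-m^2}$.

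For $t\in m\Z\cap[0,n)$ we have
\[
|\partial_tf|\le\one\{t=0,\,N<1\}+m^C\Big(1+\max_{u<n}|S_u-S_0|\Big)\int|\nabla\psi(S_t-y)|\one\{\widehat W(t,y)\ge v/2\}\,dy,
\]
and the other derivatives vanish. The integral involves only points with $|y-S_t|\ge3m^2$. Outside an event of probability $e^{-cm^3}$, the path stays within $m^2$ of $S_t$ during $[t,t+m)$. Given such a path, $\widehat W(t,y)$ has its $\PP$-law at these points. Therefore
\[
nD_n\le2ne^{-m^2}+m^Cn^3(\varpi+e^{-cm^3})\le m^{C'}v^{2p-3}+e^{-m}\le e^{-c'm}.
\]
Given a large $n'$, take $m=\lfloor c\log n'\rfloor$ with $c$ so small that $n\le n'$. Then \eqref{super} gives (b).\qed

\subsection{Blocks and depths}\label{setup}

Assume from now on that $p^*>3/2$. By \eqref{below}, we may fix $p\in(3/2,2)$ such that $\E X^{p_1}$ is bounded in $M$ for some $p_1>p$. Put $\delta=1/50$. Fix $q>2$ so close to $2$ that Lemma \ref{hardy} below holds and
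\[
\alpha:=\tfrac12\big(\tfrac p2+\tfrac pq-\tfrac32\big)>0 ,
\]
and let $s=q/(q-1)<2$. We shall choose a large $\Lambda$, and then a large $M$. Constants without subscripts depend neither on these nor on $n$.

\medskip\noindent{\it Coarse-graining.}
Let $f$ be a test function for $D_{nM}$. The points $x_t=S_{tM}/\sqrt M$, $t\in\Z$, form a standard Gaussian walk. For $b\in[n]=\{1,\dots,n\}$, let $\omega_b$ be the environment at times $(b-1)M,\dots,bM-1$. Let $\E_b$ denote integration over $\omega_b$, and $X_b(x)$ the weight $X(x_{b-1},x_b)$ computed in $\omega_b$. Set
\[
F(x,\omega)=M^{-1/2}\,P\Big[f\prod_{t=0}^{nM-1}\zeta(t,S_t)\,\Big|\,x\Big]\Big/\prod_{b\in[n]}X_b(x).
\]
This function depends on $x_0,\dots,x_n$, and $F-\ba\cdot x_0$ is invariant and square integrable. A translation of $x$ by $z$ now goes with a translation of $\omega$ by $\sqrt Mz$.

Let $P_t$ integrate $x_t$ against its Gaussian conditional law $\nu$ given $x_{t\pm1}$, and let $\nabla_t=I-P_t$. Then
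\begin{equation}\label{coarse}
\sum_tP\,\E\Big[(\nabla_tF)^2\prod_bX_b\Big]\le C_M\,\cE_{nM}(f).
\end{equation}
Indeed, fix $\omega$ and the path outside the time interval $((t-1)M,(t+1)M)$. The weighted law of the path inside has a density in $[e^{-CM},e^{CM}]$ with respect to a Gaussian bridge. It thus satisfies a Poincar\'e inequality with constant $C_M$, whatever the endpoints. Averaging over the outside path given $x$, Jensen's inequality bounds the weighted variance of $F$ in $x_t$. This variance is comparable with the variance under $\nu$, up to a factor $e^{CM}$. Summing over $t$ gives \eqref{coarse}.

\medskip\noindent{\it Depths.}
Put $\Lambda_k=2^k\Lambda$ and split $X_b=\sum_{k\ge0}X_b^k$, where
\[
X_b^0=X_b\wedge\Lambda,\qquad X_b^k=X_b\wedge\Lambda_k-X_b\wedge\Lambda_{k-1}\quad(k\ge1).
\]
The numbers $\pi_k=\E X_b^k$ do not depend on $x$ and sum to $1$. Only finitely many are non-zero, and we discard the others. Let
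\[
\xi_b^k=X_b^k/\pi_k,\qquad v_k=\pi_k^{-1}\Lambda_k^{2-2p/q+\alpha}\ge1 .
\]
As $\pi_k\le C\Lambda_k^{1-p}$ for $k\ge1$, we have
\begin{equation}\label{half}
\sum_{k\ge1}\pi_k\sqrt{v_k}\le C\Lambda^{-\alpha}.
\end{equation}
This is where $p>3/2$ is essential. We take $\Lambda$ large, so that $\pi_0\ge1/2$.

A configuration $\sigma=(\sigma_b)$ gives a depth $\sigma_b\ge0$ to each block. The block is {\it occupied} if $\sigma_b\ne0$. We write $\sigma^b$ for $\sigma$ with $\sigma_b$ reset to $0$. A {\it string} in $\sigma$ is a non-empty sequence $\bc=(b_1,\dots,b_j)$ of distinct occupied blocks, in any order. Put
\[
w_a(\bc)=\prod_{i=1}^jv_{\sigma_{b_i}}\prod_{i=2}^j\br{b_i-b_{i-1}}^{-a},\qquad
R_t(\sigma)=1\vee\max_\bc\frac{w_{4.1}(\bc)}{\br{t-b_1}^{4.1}} .
\]
One may think of $R_t$ as the waiting time that nearby traps impose at $t$. Removing a trap does not increase $R_t$, and
\begin{equation}\label{R}
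R_u\le\br{u-t}^{4.1}R_t,\qquad R_b(\sigma)\ge v_{\sigma_b}R_b(\sigma^b)\quad\text{if }\sigma_b\ne0 .
\end{equation}

\medskip\noindent{\it The hierarchy.}
For $A\subset[n]$, let $\BB_A=L^s((\omega_b)_{b\in A})$, with norm $\|\cdot\|$. In particular $\BB_\emptyset=\R$. Let $\sE_A$ be the expectation over $x$ under $P$ and over an independent $\sigma$, where the $\sigma_b$, $b\in[n]\setminus A$, are i.i.d.\ with law $\pi$, and all other $\sigma_b$ are $0$. For a function $U(x,\omega)$ define
\[
U_A(x,\sigma)=\prod_{b\in A}(I-\E_b)\prod_{b\in[n]\setminus A}\E_b\big[\xi_b^{\sigma_b}(x)\,\cdot\,\big]\;U(x,\cdot)\ \in\BB_A .
\]
There is a constant $K\ge1$ such that, for invariant $U$,
\begin{equation}\label{bessel}
\sum_AK^{-|A|}\,\sE_A\|U_A\|^2\le P\,\E\Big[U^2\prod_bX_b\Big].
\end{equation}
To see this, fix $x$ and let $N_b=I-\E_b[\xi_b^0\,\cdot\,]$. The variance decomposition for $k=0$, and Jensen's inequality for $k\ge1$, give
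\[
\E_b[X_bU^2]\ge\sum_{k\ge0}\pi_k\big(\E_b[\xi_b^kU]\big)^2+\E_b\big[X_b^0(N_bU)^2\big].
\]
Apply this to each block in turn, and let $A$ be the set of blocks where the last term is chosen. With $r=s/(2-s)$, H\"older's inequality gives
\[
\|h\|^2\le\big(\E(X\wedge1)^{-r}\big)^{|A|/r}\;\E\Big[h^2\prod_{b\in A}X_b^0\Big].
\]
Moreover $I-\E_b=(I-\E_b)N_b$, and $I-\E_b$ has norm at most $2$ on $\BB_A$. So \eqref{bessel} follows from Lemma \ref{block}(a).

We associate with $F$ the finite energies
\[
\cA_A=\sum_t\sE_A\Big[\frac{\|\nabla_tF_A(x,\sigma)\|^2+\|F_A(x,\sigma)-F_A(x,\sigma^t)\|^2}{R_t(\sigma)}\Big].
\]
The first of them is the Dirichlet form of a chain which carries its own traps.

\begin{lemma}[Mobility of the auxiliary chain]\label{sticky}
There are absolute constants $\eps_0,c>0$ such that $\sum_{k\ge1}\pi_k\sqrt{v_k}\le\eps_0$ implies $\cA_\emptyset\ge c/n$.
\end{lemma}

It remains to bound $\cA_\emptyset$ by $\cE_{nM}(f)$. A {\it probe at $t$ of size $(\eps,\Theta)$}, where $\eps^2\le\Theta$, is a family of seminorms $|\cdot|_x$ on $\BB_A$ with the following properties. It depends only on $(x_{t-1},x_t,x_{t+1})$, it is unchanged under joint translations of $x$ and of the environment, and for all $x$ and $h\in\BB_A$,
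\begin{equation}\label{probe}
|h|_x\le\eps\|h\|,\qquad\int_{\R^d}|h|_{x+z}^2\,dz\le\Theta\|h\|^2 .
\end{equation}

\begin{lemma}[Hardy inequality]\label{hardy}
Let $d\ge15$, and let $q>2$ be close enough to $2$. For every probe at $t$ of size $(\eps,\Theta)$, and every invariant function $H(x,\omega)$ with $H(x)\in\BB_A$ and $P\|H\|^2<\infty$,
\[
P\big[|H(x)|_x^2\big]\le C\eps^{2\delta}\Theta^{1-\delta}\sum_u\br{u-t}^{-5.2}P\|\nabla_uH\|^2 .
\]
The constant $C$ does not depend on $A$.
\end{lemma}

Let $x^y$ be $x$ with $x_t$ replaced by $y$. For a non-empty $B\subset\{t,t+1\}\cap[n]$, put $\E_B=\prod_{b\in B}\E_b$ and
\[
\Delta_B(x,y)=\prod_{b\in B}\big(\xi_b^0(x^y)-\xi_b^0(x)\big),\qquad m_B(x,y)=\Delta_B(x,y)-\int\Delta_B(x,y')\nu(dy').
\]

\begin{lemma}[Two families of probes]\label{probes}
(a) For $b\in A$ and $k\ge1$, the seminorms
\[
|h|_x^{b,k}=\big\|\E_b[(\xi_b^k(x)-\xi_b^0(x))h]\big\|
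\]
form a probe at $b$ with $\eps^2=\Theta=C\pi_k^{-2}\Lambda_k^{2-2p/q}$.

(b) For $B\subset A$ as above, the seminorms
\[
|h|_x^{t,B}=\Big(\int\|\E_B[m_B(x,y)h]\|^2\,\nu(dy)\Big)^{1/2}
\]
form a probe at $t$ of size $(\eps_M,C_\Lambda)$, where $\eps_M\to0$ as $M\to\infty$ for fixed $\Lambda$, uniformly in $n,t,A$.
\end{lemma}

\subsection{Proof of part (a)}

For $A\ne\emptyset$, the function $F_A$ is invariant, because $I-\E_b$ kills $\ba\cdot x_0$. By \eqref{R},
\[
\sum_tR_t^{-1}\br{u-t}^{-5.2}\le CR_u^{-1}.
\]
So Lemma \ref{hardy}, applied for fixed $\sigma$, has the following consequence. If a probe $|\cdot|^t_x$ of size $(\eps,\Theta)$ is given at each $t$ of some set, then
\begin{equation}\label{sumH}
\sum_t\sE_A\big[R_t^{-1}(|F_A|_x^t)^2\big]\le C\eps^{2\delta}\Theta^{1-\delta}\cA_A .
\end{equation}
Define
\[
\mathsf A_j=\sum_{|A|=j}\cA_A,\qquad\mathsf Q_j=\sum_{|A|=j}\sum_t\sE_A\|(\nabla_tF)_A\|^2 .
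\]
We bound $\mathsf A_j$ in three steps.

\medskip\noindent{\it Step 1: removing a trap.}
Let $b\notin A$ and $\sigma_b=k\ge1$. Since $\xi_b^k-\xi_b^0$ is centred,
\[
F_A(x,\sigma)-F_A(x,\sigma^b)=\E_b\big[(\xi_b^k-\xi_b^0)F_{A\cup\{b\}}(x,\sigma^b)\big].
\]
By \eqref{R}, the part of $\cA_A$ involving these differences is at most
\[
\sum_{b\in[n]\setminus A}\sum_{k\ge1}\frac{\pi_k}{v_k}\,\sE_{A\cup\{b\}}\Big[R_b^{-1}\big(|F_{A\cup\{b\}}|_x^{b,k}\big)^2\Big].
\]
Sum over $|A|=j$, and apply \eqref{sumH} and Lemma \ref{probes}(a) to each set $A\cup\{b\}$. By the choice of $v_k$, the total is at most
\[
C\sum_{k\ge1}\Lambda_k^{-\alpha}\mathsf A_{j+1}\le C\Lambda^{-\alpha}\mathsf A_{j+1}.
\]

\medskip\noindent{\it Step 2: moving a point next to a trap.}
Write $F_A(\sigma)$ as the sum of $F_A((\sigma^t)^{t+1})$ and two differences as in Step 1. The operator $\nabla_t$ has norm at most $2$ on $L^2(P;\BB_A)$. Also $R_t(\sigma)\ge R_t(\sigma^t)\ge cR_{t+1}(\sigma^t)$, and $\pi_0\ge1/2$. Hence the gradient part of $\cA_A$ is at most $C$ times the part treated in Step 1, plus
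\begin{equation}\label{free}
C\sum_t\sE_A\big[R_t^{-1}\|\nabla_tF_A\|^2;\ \sigma_t=\sigma_{t+1}=0\big].
\end{equation}

\medskip\noindent{\it Step 3: moving a free point.}
Fix $t$ and $\sigma$ with $\sigma_t=\sigma_{t+1}=0$. Let $G=P_tF$, so that $F_A=(\nabla_tF)_A+G_A$. The first term contributes at most $C\,\sE_A\|(\nabla_tF)_A\|^2$ to \eqref{free}.

Let $J=(\{t,t+1\}\cap[n])\setminus A$. The function $G$ does not depend on $x_t$, so $G_A$ depends on $x_t$ only through $\prod_{b\in J}\xi_b^0$. Expanding this product at $x^y$ around its value at $x$, we find
\[
G_A(x^y)=G_A(x)+\sum_{\emptyset\ne B\subset J}\E_B\big[\Delta_B(x,y)\,G_{A\cup B}(x)\big].
\]
Subtracting the average over $y$ gives
\[
(\nabla_tG_A)(x^y)=\sum_{\emptyset\ne B\subset J}\E_B\big[m_B(x,y)\,G_{A\cup B}(x)\big].
\]
When $y$ has law $\nu$, the walk $x^y$ has the same law as $x$. Therefore
\[
P\|\nabla_tG_A\|^2\le3\sum_BP\Big[\big(|G_{A\cup B}|_x^{t,B}\big)^2\Big],\qquad
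|G_{A\cup B}|_x^{t,B}\le|F_{A\cup B}|_x^{t,B}+\eps_M\|(\nabla_tF)_{A\cup B}\| .
\]
For a given set $A\cup B$ and a given $t$, there are at most three choices of $B$. We can thus sum over $t$ and $|A|=j$ using \eqref{sumH} and Lemma \ref{probes}(b).

\medskip\noindent{\it Conclusion.}
For $M$ so large that $\eps_M\le1$, the three steps give
\[
\mathsf A_j\le C(\mathsf Q_j+\mathsf Q_{j+1}+\mathsf Q_{j+2})+\eps'(\mathsf A_{j+1}+\mathsf A_{j+2}),\qquad
\eps'=C\Lambda^{-\alpha}+C_\Lambda\eps_M^{2\delta}.
\]
Choose $\Lambda$, and then $M$, so that $4K^2\eps'\le1$ and the sum in \eqref{half} is at most $\eps_0$. Multiply by $K^{-j}$ and sum over $j\le n$. The terms containing $\eps'$ are absorbed by the left-hand side. By Lemma \ref{sticky}, \eqref{bessel} and \eqref{coarse},
\[
\frac cn\le\cA_\emptyset\le\sum_jK^{-j}\mathsf A_j\le C\sum_jK^{-j}\mathsf Q_j\le C_M\,\cE_{nM}(f).
\]
This holds for all $f$ and $n$, with $M$ fixed. Hence $\mu>0$.\qed

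\section{Proofs of the three lemmas}\label{s4}

\pf{Proof of Lemma \ref{sticky}}
We reduce the claim to an electrical network, and then construct a flow of energy $O(n)$. Related one-dimensional models, with edges that are blocked for heavy-tailed times, are studied in \cite{BP}.

\medskip\noindent{\it Step 1: a network.}
The function $F_\emptyset-\ba\cdot x_0$ depends only on $\sigma$ and on the increments $x_b-x_{b-1}$, $b\in[n]$. Pin $x_{-1}=0$ and put
\[
\varphi(t,\sigma)=P\big[F_\emptyset(x,\sigma)\;\ba\cdot(x_t-x_{t-1})\big],\qquad0\le t\le n+1 .
\]
Then $\varphi(0,\cdot)=1$ and $\varphi(n+1,\cdot)=0$. The variable $\ba\cdot(2x_t-x_{t-1}-x_{t+1})$ has variance $2$ and is killed by $P_t$. Together with Bessel's inequality, this gives
\begin{gather*}
(\varphi(t,\sigma)-\varphi(t+1,\sigma))^2\le2P[(\nabla_tF_\emptyset)^2],\\
\sum_t(\varphi(t,\sigma)-\varphi(t,\sigma^b))^2\le P[(F_\emptyset(\sigma)-F_\emptyset(\sigma^b))^2].
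\end{gather*}
Let $\pi(\sigma)=\prod_b\pi_{\sigma_b}$. Join $(t,\sigma)$ to $(t+1,\sigma)$ by a horizontal edge of conductance $\pi(\sigma)/R_t(\sigma)$. If $\sigma_b\ne0$, join $(t,\sigma)$ to $(t,\sigma^b)$ by a vertical edge of conductance $\pi(\sigma)/R_b(\sigma)$. The energy of $\varphi$ in this network is at most $2\cA_\emptyset$.

Suppose that a random path from $\{t=0\}$ to $\{t=n+1\}$ crosses each edge $e$ on average $\mathfrak j(e)$ times. Then $1\le\sum_e\mathfrak j(e)|d\varphi(e)|$. By the Cauchy--Schwarz inequality, it suffices to find such a path with
\begin{equation}\label{flow}
\sum_e\mathfrak j(e)^2/\mathrm{cond}(e)\le Cn .
\end{equation}

\medskip\noindent{\it Step 2: the path.}
Write $w=w_{2.1}$ and sample $\sigma$ from $\pi$. Select a string of maximal weight $w$, breaking ties by a fixed rule. Remove its blocks and repeat. This partitions the occupied blocks into {\it selected} strings, each with $w\ge1$.

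If a selected string is cut into a prefix $\bc'$ and a suffix $\bc''$ across a gap $h$, then $w(\bc)=w(\bc')w(\bc'')\br h^{-2.1}$. By maximality $w(\bc'),w(\bc'')\le w(\bc)$. Consequently
\begin{equation}\label{max}
\br h^{2.1}\le w(\bc),\qquad w(\bc')\br h^{-2.1}\ge1 .
\end{equation}
Let $|\bc|$ be the number of blocks of $\bc$, and put $r(\bc)=\lceil\sqrt{w(\bc)}\,\rceil+\diam\bc$. By \eqref{max}, selected strings satisfy
\begin{equation}\label{adm}
r(\bc)\le2|\bc|\sqrt{w(\bc)} .
\end{equation}

Give each selected string an independent radius $\rho_\bc$, uniform on $\{r(\bc),\dots,2r(\bc)-1\}$. Let $d_t(\bc)$ be the distance from $t$ to the convex hull of $\bc$. Let $\sigma[t]$ be $\sigma$ with all selected strings such that $d_t(\bc)\le\rho_\bc$ removed.

The path starts at $(0,\sigma[0])$ and goes horizontally from $(t-1,\sigma[t-1])$ to $(t,\sigma[t-1])$. If $t\le n$, it then goes vertically to $(t,\sigma[t])$, treating one string at a time. It removes the blocks of a string in their order, and restores them in the reverse order. The missing part of the string being treated is therefore always a prefix. Each string is removed at most once and restored at most once.

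\medskip\noindent{\it Step 3: resistances along the path.}
We claim that every visited vertex $(t,\sigma')$ with $t\le n$ satisfies
\begin{equation}\label{Rb}
R_b(\sigma')\le\br{t-b}^2\quad\text{for all }b .
\end{equation}
Let $\tilde\bc$ be a string in $\sigma'$, with first block $b_1$. Let $\bc$ be the earliest selected string which meets it. All blocks of $\tilde\bc$ were available when $\bc$ was selected, so $w(\tilde\bc)\le w(\bc)$. Since $\bc$ is at least partly present in $\sigma'$, we have $d_t(\bc)\ge\rho_\bc\ge\sqrt{w(\bc)}$. Thus
\[
w(\tilde\bc)\le(|t-b_1|+\diam\tilde\bc)^2,\qquad
w_{4.1}(\tilde\bc)\le\frac{w(\tilde\bc)}{(1+\diam\tilde\bc)^2}\le\br{t-b_1}^2 .
\]
As $\br{t-b_1}\le\br{t-b}\br{b-b_1}$, the claim follows.

\medskip\noindent{\it Step 4: congestion.}
We now sum over abstract strings, that is, sequences of distinct positions with depths $k_i\ge1$. Put $\hat\pi(\bc)=\prod_i2\pi_{k_i}$. Adding $\bc$ on unoccupied blocks multiplies $\pi(\sigma)$ by at most $\hat\pi(\bc)$. Since $\sum_h\br h^{-1.05}<\infty$, for small $\eps_0$ we have
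\begin{equation}\label{strings}
\sum_{\bc:\,b_1=0}|\bc|^2\hat\pi(\bc)\sqrt{w(\bc)}\le\sum_{j\ge1}j^2(2\eps_0)^jC^{j-1}\le1 .
\end{equation}
A selected string which is absent at a visited vertex $(t,\sigma')$ satisfies \eqref{adm} and $d_t(\bc)\le2r(\bc)$. Each string has at most $6r(\bc)$ translates with the latter property. By \eqref{strings}, the sum of $\hat\pi$ over all strings with these two properties is at most $C$. So the sum of $\prod_{\bc\in\mathcal D}\hat\pi(\bc)$ over all families $\mathcal D$ of such strings is at most $e^C$.

For a horizontal edge starting at $(t,\sigma')$, this gives $\mathfrak j(e)\le C\pi(\sigma')$. By \eqref{Rb}, $R_t(\sigma')=1$ whenever $\mathfrak j(e)>0$. The horizontal edges thus contribute at most $C\sum_e\mathfrak j(e)=C(n+1)$ to \eqref{flow}.

Now let $e$ join $(t,\sigma')$ to $(t,(\sigma')^b)$. If the path uses $e$, then $\sigma$ is obtained from $\sigma'$ by adding a family $\mathcal D$ as above and the prefix $\bc'$ which precedes $b$ in its selected string $\bc$. The prefix is empty or satisfies the second inequality in \eqref{max}. So we may insert the factor $\sqrt{w(\bc')}\br h^{-1.05}\ge1$, and the sum of $\hat\pi(\bc')$ over all possible prefixes is at most $C$. Moreover $\br{t-b}\le4r(\bc)$, and $\rho_\bc$ must take one prescribed value. Given $\sigma$, this has probability at most $1/r(\bc)\le4/\br{t-b}$. Hence
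\[
\mathfrak j(e)\le C\pi(\sigma')/\br{t-b}.
\]
By \eqref{Rb}, $\mathfrak j(e)/\mathrm{cond}(e)\le C\br{t-b}$. The vertical edges thus contribute to \eqref{flow} at most $C\sum_e\mathfrak j(e)\br{t-b}$. This is bounded by $C$ times the expectation of $\sum_{\bc\text{ selected}}|\bc|\,r(\bc)$, which is at most $Cn$ by \eqref{adm} and \eqref{strings}.\qed

\pf{Proof of Lemma \ref{hardy}}
For $\ell\ge2$, let $P^{(\ell)}$ integrate out the points $x_u$ with $|u-t|<\ell$, given the others. We first prove the vector-valued Poincar\'e inequality
\begin{equation}\label{poinc}
P\|H-P^{(\ell)}H\|^2\le C\ell^{2+\delta}\sum_{|u-t|<\ell}P\|\nabla_uH\|^2 .
\end{equation}
Fix the outside points, and let $\mathcal L=\sum_{|u-t|<\ell}\nabla_u$. On the $k$-th Wiener chaos of the bridge, $P_u$ acts as the $k$-th tensor power of an orthogonal projection. The spectral gap of $\mathcal L$ is therefore attained on linear functions, where it equals $1-\cos(\pi/2\ell)$.

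Consider the operator $T(h_u)=\mathcal L^{-1}\sum_u\nabla_uh_u$, from $\ell^2(L^2(P;L^s))$ to $L^2(P;L^s)$. It maps $(\nabla_uH)_u$ to $H-P^{(\ell)}H$. For $s=2$ its norm is at most $C\ell$. The operator $e^{-\tau\mathcal L}(I-P^{(\ell)})$ has norm at most $2$ on $L^2(P;L^1)$, and at most $e^{-c\tau/\ell^2}$ on $L^2(P;L^2)$. By the Riesz--Thorin theorem for mixed norms \cite{BeP}, its norm on $L^2(P;L^{3/2})$ is at most $2e^{-c'\tau/\ell^2}$. Integrating in $\tau$, we see that $T$ has norm at most $C\ell^{5/2}$ for $s=3/2$. A second interpolation gives the norm $C\ell^{1+\delta/2}$ for $s$ close to $2$. This proves \eqref{poinc}, with constants independent of the underlying measure space.

Next, condition on the points with $|u-t|\ge\ell$ and on the two increments adjacent to $t$. Then $x_t$ is Gaussian with variance $(\ell-1)/2$ in each coordinate. If an invariant function $H'$ does not depend on the points with $|u-t|<\ell$, then \eqref{probe} gives
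\[
P[|H'|_x^2]\le\min(\eps^2,C\Theta\ell^{-d/2})P\|H'\|^2\le C\eps^{2\delta}\Theta^{1-\delta}\ell^{-(1-\delta)d/2}P\|H'\|^2 .
\]
The final bound also holds for $\ell=1$ and any invariant $H'$, because $\eps^2\le\Theta$.

Put $H_0=H$ and $H_j=P^{(2^j)}H$ for $j\ge1$. The last display shows that $P[|H_j|_x^2]\to0$. Apply it also to $H_j-H_{j+1}$, whose norm in $L^2(P;\BB_A)$ is at most that of $H-H_{j+1}$. By \eqref{poinc}, the triangle inequality, and the Cauchy--Schwarz inequality with weights $2^{j\delta}$,
\[
P[|H|_x^2]\le C\eps^{2\delta}\Theta^{1-\delta}\sum_{j\ge0}2^{j(2+2\delta-(1-\delta)d/2)}\sum_{|u-t|<2^{j+1}}P\|\nabla_uH\|^2 .
\]
For $d\ge15$ we have $(1-\delta)d/2-2-2\delta\ge5.31$, and the lemma follows.\qed

\pf{Proof of Lemma \ref{probes}}
Since $s\le2$, Minkowski's inequality bounds an $L^2$ norm (in $y$ or $z$) of $L^s$ norms by the $L^s$ norm of the $L^2$ norms. So it suffices to prove \eqref{probe} when $h$ depends only on the blocks that are integrated out. We use the duality between $L^s$ and $L^q$.

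\medskip\noindent{\it Step 1: translates.}
For an integer $i\ge1$, let $X^{(i)}$ be the block weight restricted to bridges which stay within distance $i\sqrt M$ of the straight line. Put $X^{(0)}=0$. We have $\E(X-X^{(i)})\le Ce^{-ci^2}$. Interpolation with the $L^{p_1}$ bound gives $\E(X-X^{(i)})^p\le Ce^{-ci^2}$.

Now $X^k=\chi_k(X)$, where $\chi_k$ is $1$-Lipschitz with values in $[0,\Lambda_k]$. Centring the differences $\chi_k(X^{(i)})-\chi_k(X^{(i-1)})$, we obtain
\[
\xi_b^k(x)-1=\sum_{i\ge1}\mathfrak d_i(x),\qquad\E\mathfrak d_i=0,\qquad\|\mathfrak d_i\|_q\le C\pi_k^{-1}\Lambda_k^{1-p/q}e^{-ci^2}.
\]
At each time, $\mathfrak d_i(x)$ depends only on the environment within distance $2i\sqrt M$ of the line.

Divide the space of translations $z$ into cubes of side $5i$, and use $2^d$ colours so that cubes of the same colour do not touch. For $\psi\in L^2(\R^d)$, the integrals of $\psi(z)\mathfrak d_i(x+z)$ over the cubes of one colour are independent and centred. For such variables, the Marcinkiewicz--Zygmund inequality gives $\|\sum N_j\|_q^2\le C\sum\|N_j\|_q^2$. Hence
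\[
\Big\|\int\psi(z)\mathfrak d_i(x+z)\,dz\Big\|_q\le Ci^{d/2}\|\mathfrak d_i\|_q\|\psi\|_2 .
\]
Summing over $i$ and using duality, we get both bounds in \eqref{probe} for the seminorm $|\E_b[(\xi_b^k-1)h]|$, with $\eps^2=\Theta=C\pi_k^{-2}\Lambda_k^{2-2p/q}$. Taking the difference of the cases $k$ and $0$ proves (a).

The same argument applies to a product of factors $\xi_b^0-1$ in two different blocks, each evaluated along its own line. Since $\Delta_B$ is a signed sum of at most four such products, we get the second bound in \eqref{probe} for $m_B$, with $\Theta=C_\Lambda$. Here we fix $y-x_t$ and then average over it.

\medskip\noindent{\it Step 2: smallness.}
It remains to show that $\|\int\psi(y)m_B(x,y)\nu(dy)\|_q\to0$, uniformly in $x$ and in $\psi$ with $\|\psi\|_{L^2(\nu)}\le1$. We may assume that $\int\psi\,d\nu=0$, and then replace $m_B$ by $\Delta_B$. Expanding $\Delta_B$ and using $\xi_b^0\le2\Lambda$, it suffices to consider
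\[
\Gamma=\int\psi(y)\prod_{b\in B'}X_b^0(x^y)\,\nu(dy),\qquad\emptyset\ne B'\subset B .
\]
By shear invariance we may take $x_{t-1}=x_{t+1}=0$. Then
\[
\E\Gamma^2=\iint\psi(y)\psi(y')\prod_{b\in B'}\E\big[X_b^0(x^y)X_b^0(x^{y'})\big]\,\nu(dy)\nu(dy').
\]
The kernel is bounded by $\Lambda^4$. By Lemma \ref{block}(b), it converges almost everywhere to a constant, hence also in $L^2(\nu\otimes\nu)$. The constant is killed by $\psi$, so $\E\Gamma^2\to0$ uniformly in $\psi$. Since $|\Gamma|\le\Lambda^2$, the convergence also holds in $L^q$.\qed

\end{document}
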